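\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\ha{{\hat a}}
\def\eps{{\varepsilon}}
\def\one{{\mathbf 1}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}
\def\supp{\operatorname{supp}}
\def\Real{\operatorname{Re}}
\def\Pf{\noindent{\bf Proof.} }

\begin{document}

\title[Convex domains with localized kernels]
{Convex domains with highly localized orthogonal polynomial kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth cutoff in the total degree of an orthogonal polynomial expansion produces rapidly decaying kernels on the ball and the simplex, but not on the cube. The semialgebraic convex bodies on which such decay is possible are determined in every dimension: they are the trace one sections of symmetric cones. On any other such body localization fails for every weight and every cutoff function. On these bodies it holds for every smooth positive weight.
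\end{abstract}

\maketitle

\section{Introduction}

Our goal is to find the convex domains in $\RR^d$ on which orthogonal polynomials, arranged by total degree, induce rapidly decaying kernels. Needlets and weighted Triebel-Lizorkin and Besov spaces are built from kernels of this kind. We solve the problem in all dimensions for convex bodies that are semialgebraic, that is, described by finitely many polynomial inequalities.

\subsection{The ball, the simplex, and the cube}

Let $K\subset\RR^d$ be a compact convex set with nonempty interior $K^\circ$. By a {\em weight} we mean a function $w\in L^1(K)$ which is positive and continuous on an open subset of $K^\circ$ of full measure. Let $\cV_j(w)$ be the space of orthogonal polynomials of total degree $j$ in $L^2(w)$ and let $P_j(w;x,y)$ be its reproducing kernel. A {\em cutoff function} is a nonzero, real, compactly supported $\ha\in C^\infty[0,\infty)$ which is constant near $0$. Put
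\begin{equation}\label{Ln}
L_n(x,y):=\sum_{j=0}^\infty \ha\Big(\frac jn\Big)P_j(w;x,y).
\end{equation}
Distances are measured in the Dubiner metric (see \cite{DP})
$$
\rho(x,y):=\max_{|\xi|=1}\Big|\sqrt{\ell_\xi(x)}-\sqrt{\ell_\xi(y)}\Big|,
\qquad \ell_\xi(x):=x\cdot\xi-\min_{z\in K}z\cdot\xi,
$$
and $W(n;x)$ denotes the integral of $w$ over the $\rho$-ball $B(x,1/n)$. The kernels are {\em highly localized} if for every $\s>0$
\begin{equation}\label{HL}
|L_n(x,y)|\le\frac{c_\sigma}{\sqrt{W(n;x)}\sqrt{W(n;y)}}\big(1+n\rho(x,y)\big)^{-\sigma},
\quad x,y\in K,\ n\ge1.
\end{equation}

Such estimates are known on the interval \cite{PX1}, the ball \cite{PX2}, the simplex \cite{IPX1} and the solid cone \cite{X1}. They concern special weights, for which one has an addition formula or a second order differential operator (see \cite{CKP}). The survey \cite{X2} points out how few examples there are.

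On the cube localization fails for the Legendre and Chebyshev weights \cite{IPX1}. Ivanov, Petrushev and Xu \cite[\S1.1]{IPX2} took this contrast with the ball as their starting point. They got around it by means of multivariate cutoff functions, which require a product structure. This leaves the question of what distinguishes the ball and the simplex, and which other domains behave like them.

Our negative results need much less than \eqref{HL}, namely
\begin{equation}\label{weak}
\sup_{n\ge1}\sup_{x\in K}\int_K|L_n(x,y)|\big(1+n|x-y|\big)^\sigma w(y)\,dy<\infty
\quad\mbox{for every }\sigma>0.
\end{equation}
Summation over dyadic annuli derives \eqref{weak} from \eqref{HL}, with $\rho$ replaced by any metric which dominates $c|x-y|$ and for which $w$ is doubling.

\subsection{The domains which admit localization}

Let $J$ be a Euclidean Jordan algebra and $J_+$ its cone of squares, which is a symmetric cone; see \cite{FK}.

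\begin{definition}
A Jordan body is a convex body affinely equivalent to a set of the form $\{x\in J_+:\tr x=1\}$.
\end{definition}

The simple algebras give a point, the balls, the positive semidefinite Hermitian matrices of trace one over $\RR$, $\CC$ or the quaternions, and one body of dimension $26$. A general Jordan body is the convex hull of finitely many of these, placed in affinely independent subspaces. For $d=2$ one gets the triangle and the ellipse. For $d=3$ one gets the tetrahedron, the ellipsoid and the cone over an ellipse.

\begin{theorem}\label{thm:main}
For a semialgebraic convex body $K\subset\RR^d$ the following are equivalent:

$(i)$ Condition \eqref{weak} holds for some weight and some cutoff function.

$(ii)$ $K$ is a Jordan body.

$(iii)$ The kernels \eqref{Ln} are highly localized for every strictly positive $w\in C^\infty(K)$ and every cutoff function.
\end{theorem}

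The implication $(ii)\Rightarrow(iii)$ is contained in the next theorem, which requires no explicit knowledge of the orthogonal polynomials. We denote by $\det_i$ the determinants of the simple ideals of $J$.

\begin{theorem}\label{thm:suff}
Let $K$ be a Jordan body and $w=\varphi\prod_i\det_i^{\alpha_i}$, where $\alpha_i\ge0$ and $\varphi\in C^\infty(K)$ is strictly positive. Then $w$ is doubling for $\rho$, and the kernels \eqref{Ln} are highly localized for every cutoff function.
\end{theorem}

For nonconstant $\varphi$ we know of no earlier result of this kind in dimension $d\ge2$, even on the ball.

The main point is the implication $(i)\Rightarrow(ii)$. Localization makes the largest ellipses inscribed in $K$ vary so regularly that the number of their contacts with $\partial K$ is generically constant. A winding number argument shows that this number is the degree of $\partial K$. Thus all complex intersections of these ellipses with the algebraic boundary are real tangencies. It follows that the equation of $\partial K$ is a hyperbolic polynomial of a special kind, from which a Jordan product can be read off.

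\subsection{Outline of the paper}

In \S\ref{sec:baran} we turn \eqref{weak} into a smoothness property of the Baran metric. In \S\ref{sec:conics} we study the extremal ellipses and in \S\ref{sec:count} we count their contacts. The Jordan algebra is constructed in \S\ref{sec:jordan}, which completes the proof of $(i)\Rightarrow(ii)$. Theorem~\ref{thm:suff} is proved in \S\ref{sec:suff}. The implication $(iii)\Rightarrow(i)$ holds because Lebesgue measure is doubling for $\rho$ \cite[Theorem 2.3]{DP}. Section~\ref{sec:disc} contains comments and open questions, and \S\ref{sec:app} contains the proof of a compactness lemma.

\smallskip\noindent
{\bf Notation.} $\Pi_n$ is the space of polynomials of total degree $\le n$ and $\|\cdot\|_\infty$ is the uniform norm on $K$. The constants $c,c'>0$ may change from line to line. We write $O(n^{-\infty})$ for a quantity which is $O(n^{-k})$ for every $k$. Standard facts about semialgebraic sets are taken from \cite{BCR}.

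\section{Localized kernels and the Baran metric}\label{sec:baran}

In this section $K$ is any convex body. For $x\in K^\circ$ let $D_x$ be the set of all $v\in\RR^d$ such that some ellipse $m+(x-m)\cos\theta+v\sin\theta$ lies in $K$. Put
$$
H(x,\xi):=\max_{v\in D_x}\xi\cdot v,\qquad E_x:=\{\xi:H(x,\xi)\le1\}.
$$
By the results of Burns, Levenberg, Ma'u and R\'ev\'esz \cite{BLMR}, $D_x$ is the unit ball of a norm, the Baran metric, which depends continuously on $x$. Moreover, the pluripotential equilibrium measure of $K$ is $d!(2\pi)^{-d}|E_x|\,dx$.

Let $w$ be a weight, positive and continuous on the open set $U$, and let $S_n:=\sum_{j\le n}P_j(w;\cdot,\cdot)$. Since $w>0$ a.e., the Remez inequality \cite{BG} gives the Bernstein-Markov property $\max_KS_n(x,x)=e^{o(n)}$. By \cite[Theorem B]{BBW} the normalized measures $S_n(x,x)w(x)dx$ then converge to the equilibrium measure, so that
\begin{equation}\label{BBW}
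n^{-d}S_n(x,x)w(x)\,dx\to(2\pi)^{-d}|E_x|\,dx\quad\mbox{weakly}.
\end{equation}
Define
$$
f_{n,x}(u):=n^{-d}w(x)S_n\Big(x,x+\frac un\Big),\qquad
k_x(u):=(2\pi)^{-d}\int_{E_x}e^{i\xi\cdot u}d\xi.
$$
Limits of $f_{n,x}$ are studied in \cite{KL} and, for symmetric convex bodies, in \cite{Hu}. We need only convergence in the mean, for which we adapt an argument of Lubinsky \cite{Lu}.

\begin{lemma}\label{lem:limit}
For every closed Euclidean ball $B\subset U$ and every $R>0$,
$$
\int_B\sup_{|u|\le R}|f_{n,x}(u)-k_x(u)|\,dx\to0.
$$
\end{lemma}

\Pf Comparison with the Legendre weight on small cubes gives $S_n(y,y)\le cn^d$ in a neighborhood of $B$. Fix $x\in B$ and $\eps>0$. The polynomials
$$
Q_n(y):=n^{-d}w(x)S_n(x,y)\Big(1-\frac{|y-x|^2}{(\operatorname{diam}K)^2}\Big)^{\lfloor\eps n\rfloor}
$$
have degree $\le(1+2\eps)n$ and, by the Bernstein-Markov property, are uniformly bounded on $K$. By Bernstein's inequality the $f_{n,x}$ are locally equicontinuous. Let $f$ be the limit of a subsequence. It is also the limit of $Q_n(x+\cdot/n)$.

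If $v$ is interior to $D_x$, there is an ellipse $\gamma\subset K^\circ$ with $\gamma(0)=x$, $\gamma'(0)=v$. Bernstein's inequality for the trigonometric polynomials $Q_n(\gamma(\theta)+u/n)$ gives in the limit $|\partial_v^kf(u)|\le c(1+2\eps)^k$ for all $k$ and $u$. Since $v$ and $\eps$ are arbitrary, $\supp\hat f\subset E_x$. The reproducing property and Fatou's lemma give $\|f\|_2^2\le f(0)$. Hence
$$
\|f-k_x\|_2^2=\|f\|_2^2-2f(0)+k_x(0)\le k_x(0)-f(0).
$$
In particular $\limsup f_{n,x}(0)\le k_x(0)$, and \eqref{BBW} implies $f_{n,x}(0)\to k_x(0)$ in $L^1(B)$. Along any subsequence on which this convergence holds a.e., the last display shows that $f_{n,x}\to k_x$ locally uniformly for a.e.\ $x$. Dominated convergence finishes the proof. \qed

\begin{proposition}\label{prop:smooth}
If \eqref{weak} holds, then $H(x,\cdot)\in C^\infty(\RR^d\setminus\{0\})$ and for every multi-index $\beta$
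\begin{equation}\label{smooth}
|\partial_\xi^\beta H^2(x,\xi)|\le c_\beta H(x,\xi)^{2-|\beta|},\quad x\in K^\circ,\ \xi\ne0.
\end{equation}
\end{proposition}

\Pf We have $L_n=-\int_0^\infty\ha'(t)S_{\lfloor tn\rfloor}\,dt$. By Lemma~\ref{lem:limit}, the functions $n^{-d}w(x)L_n(x,x+u/n)$ converge in $L^1_{\rm loc}(U\times\RR^d)$ to the inverse Fourier transform $\kappa_x(u)$ of $\ha(H(x,\cdot))$. By \eqref{weak} and Fatou's lemma,
$\int|\kappa_x(u)|(1+|u|)^\sigma du\le c_\sigma$ for a.e.\ $x$, and by continuity for all $x\in K^\circ$. Thus each derivative of $\ha(H(x,\cdot))$ is bounded uniformly in $x$. Inverting $\ha$ near a point $t_0>0$ with $\ha'(t_0)\ne0$ gives \eqref{smooth} where $H=t_0$. Homogeneity gives it everywhere. \qed

\section{Extremal conics}\label{sec:conics}

An interval is a Jordan body, so let $d\ge2$. Throughout \S\S\ref{sec:conics}-\ref{sec:jordan} we assume that $K$ is semialgebraic and that \eqref{smooth} holds.

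\subsection{Two extremal problems}

Put $V:=\RR\times\RR^d$, denote the first coordinate by $\tr$, and identify $K$ with $\{1\}\times K$. Let $C$ be the cone generated by $K$, $\Omega$ its interior and $C^*\subset V^*$ the dual cone. A {\em conic} is a map
$$
\gamma(\theta)=m+\Real(\zeta e^{i\theta}),\qquad m\in V,\quad\zeta\in V_\CC:=V+iV,
$$
with values in $C$. It is also determined by $x:=\gamma(0)$, $v:=\gamma'(0)$, $y:=\gamma(\pi)$, since
\begin{equation}\label{param}
(1+s^2)\gamma(\theta)=s^2x-2sv+y,\qquad s=-\cot(\theta/2).
\end{equation}

\begin{definition}
A certificate of a conic $\gamma$ is a finite family of distinct angles $\theta_j$ and functionals $\ell_j\in C^*\setminus\{0\}$ such that $\sum\ell_j=\tr$ and $\ell_j(\gamma(\theta_j))=0$. A conic with a certificate is called extremal.
\end{definition}

Extremal conics are the homogeneous form of the maximal ellipses of \cite{BLMR}. We write $s_j:=-\cot(\theta_j/2)$. For $x\in C$ and $p\in V^*$ set
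$$
G(x,p):=\max\{2p(v)-\tr y:\ (x,v,y)\mbox{ is a conic}\}.
$$
Since $\ell(v)^2\le\ell(x)\ell(y)$ for $\ell\in C^*$, maximizers exist and stay bounded when $(x,p)$ does. The function $G$ is semialgebraic, concave and homogeneous in $x$, and convex in $p$.

\begin{lemma}\label{lem:dual}
$(a)$ For each $\zeta$ the minimum of $\tr m$ over the conics with this $\zeta$ is attained. The minimizers are exactly the extremal conics with this $\zeta$, and they all have the same certificates.

$(b)$ Let $(x,v,y)$ have a certificate with all $\theta_j\ne0$ and put $p:=\sum s_j\ell_j$. Then $(x,v,y)$ is a maximizer for $G(x,p)$, and every maximizer has this certificate. Also, $2v$ is a subgradient of $G(x,\cdot)$ at $p$, and $\sum s_j^2\ell_j$ is a supergradient of $G(\cdot,p)$ at $x$. If $x\in\Omega$, every maximizer for every $p$ arises in this way.

$(c)$ For $x\in K^\circ$ we have $G(x,p)=p(x)^2+H(x,\xi)^2$, where $\xi$ is the restriction of $p$ to $\{0\}\times\RR^d$.
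\end{lemma}

\Pf If $\ell_j\in C^*$ and $\sum\ell_j=\tr$, then every conic satisfies
\begin{align*}
\tr m+\Real\sum e^{i\theta_j}\ell_j(\zeta)&=\sum\ell_j(\gamma(\theta_j))\ge0,\\
\sum s_j^2\ell_j(x)-2\sum s_j\ell_j(v)+\tr y&=\sum(1+s_j^2)\ell_j(\gamma(\theta_j))\ge0.
\end{align*}
This gives all of (a) and (b) except the existence of certificates for optimizers.

The conics form a closed convex cone $\cE$. Its dual consists of the finite sums $\gamma\mapsto\sum\ell_j(\gamma(\theta_j))$ with $\ell_j\in C^*$. Indeed, these form a closed cone, being generated by a compact subset of an open half-space. The affine subspace on which $\zeta$ is fixed meets the interior of $\cE$, and so does the one on which $x\in\Omega$ is fixed. Hence an optimizer has a Lagrange multiplier in $\cE^*$. Comparing coefficients with the two displays turns it into the required certificate.

For (c), the conics with $x\in K^\circ$, $\tr v=0$, $\tr y=1$ are the ellipses which define $D_x$. All conics through $x$ are obtained from them by the substitutions $(v,y)\mapsto(ax+bv,\,a^2x+2abv+b^2y)$. The objective becomes $2ap(x)-a^2+2bp(v)-b^2$, and it remains to maximize over $a,b\in\RR$ and $v\in D_x$. \qed

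\subsection{Uniqueness}

By (c) and \eqref{smooth}, the gradient $\partial_pG(x,\cdot)$ is Lipschitz with constant $c\tr x$ for $x\in\Omega$. For $x\in C$ and $x_1\in\Omega$ we have $G(x+\eps x_1,p)\ge G(x,p)$, and compactness of the maximizers shows that the left side tends to the right side as $\eps\downarrow0$. Hence $G(x,\cdot)$ is differentiable for {\em every} $x\in C$.

For $x\in\Omega$, $G(x,\cdot)$ is the square of a norm, and it is strictly convex. Otherwise $H(x,\cdot)$ would be constant on a segment of a line which misses $0$. A smooth semialgebraic function is analytic, so $H(x,\cdot)$ would be constant on the whole line, which is absurd. Thus $\partial_pG(x,\cdot):V^*\to V$ is a bijection.

Let $(x,v,y)$ be extremal with $x\in\Omega$, and put
$$
x(t):=x+2tv+t^2y,\qquad p(t):=\sum\frac{s_j}{1+ts_j}\,\ell_j.
$$
Then $\ell_j(x(t))=\ell_j(x)(1+ts_j)^2$. So for small $t$ the conic $(x(t),v+ty,y)$ has a certificate with the same $\ell_j$ and with $s_j/(1+ts_j)$ in place of $s_j$. Lemma~\ref{lem:dual}(b) gives
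\begin{equation}\label{ham}
x'(t)=\partial_pG(x(t),p(t)),\qquad p'(t)=-\partial_xG(x(t),p(t)),
\end{equation}
where the second equation holds whenever $\partial_xG$ exists.

\begin{lemma}\label{lem:unique}
$(a)$ For every $\zeta\in V_\CC$ there is exactly one extremal conic $\gamma_\zeta$. It depends continuously on $\zeta$.

$(b)$ If $\gamma_\zeta$ meets $\Omega$, its certificate is unique.

$(c)$ The map $\Psi:\zeta\mapsto(\gamma_\zeta(0),\sum s_j\ell_j)$ is a semialgebraic homeomorphism of $\{\zeta:\gamma_\zeta(0)\in\Omega\}$ onto $\Omega\times V^*$.
\end{lemma}

\Pf (a) Let $\gamma$ and $\gamma+z$ be extremal. They have a common certificate, and after a rotation of $\theta$ we may assume that all $\theta_j\ne0$. The two conics $\gamma+\frac12(1\pm\sin\theta)z$ have this certificate and the same value $x$ at $0$. Their velocities there differ by $z$. Since $G(x,\cdot)$ is differentiable, Lemma~\ref{lem:dual}(b) gives $z=0$. Continuity follows from uniqueness, because the minimum of $\tr m$ is a finite convex function of $\zeta$.

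(b) We may assume $\gamma_\zeta(0)\in\Omega$. The first equation in \eqref{ham} determines the rational function $p(t)$. Together with $\sum\ell_j=\tr$, this determines the certificate.

(c) The map $\Psi$ is semialgebraic and onto. It is continuous since $p$ is the unique solution of $\partial_pG(x,p)=2v$. By invariance of domain it suffices to prove injectivity. Two conics with the same image $(x,p)$ have the same certificate and the same $v$. Write them as $(x,v,y)$ and $(x,v,y+z)$.

If $p=a\tr$, then $G(x,p)=a^2\tr x$ forces $y=y+z=2av-a^2x$. Otherwise consider $\delta:=G(x(t)+t^2z,\cdot)-G(x(t),\cdot)$ in a neighborhood of $p$. It is $O(t^2)$, since $G$ is locally Lipschitz, and its third derivatives are bounded by \eqref{smooth}. Central differences with step $|t|^{2/3}$ show that $\nabla\delta=O(|t|^{4/3})$. But $\nabla\delta(p(t))=2tz$ by \eqref{ham}. Hence $z=0$. \qed

\section{The number of contact points}\label{sec:count}

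The Zariski closure of $\partial C$ is the zero set of a homogeneous polynomial $h=h_1\cdots h_l$, where the $h_i$ are distinct and irreducible over $\RR$. They are irreducible over $\CC$ as well, since their real zero sets have codimension one. The points with $dh\ne0$ are dense in $\partial C$, and each $h_i$ vanishes at some of them. Near such a point $\partial C$ coincides with the smooth hypersurface $\{h=0\}$. Put $r:=\deg h$.

\begin{theorem}\label{thm:contacts}
For every $\zeta\in V_\CC$ there are angles $\theta_1,\dots,\theta_r$, not necessarily distinct, such that $\gamma_\zeta(\theta_j)\in\partial C$ and
\begin{equation}\label{factor}
|h(\gamma_\zeta(\theta))|=2^{-r}|h(\zeta)|\prod_{j=1}^r|e^{i\theta}-e^{i\theta_j}|^2,\quad\theta\in\RR.
\end{equation}
\end{theorem}

We first show that $G$ is analytic across almost all hypersurfaces.

\begin{lemma}\label{lem:analytic}
There are a polynomial $g\not\equiv0$ on $V$ and a semialgebraic set $Z\subset\Omega\times V^*$ of codimension $\ge2$ such that $G$ is analytic near every $(x,p)\in(\Omega\times V^*)\setminus Z$ with $g(x)\ne0$.
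\end{lemma}

\Pf The continuous function $G$ is a root of a square-free polynomial whose coefficients are polynomials in $(x,p)$. Let $\Delta(x,p)$ be the product of its leading coefficient and its discriminant. Then $G$ is analytic where $\Delta\ne0$. Let $g$ be the product of the irreducible factors of $\Delta$ which do not involve $p$. Let $Z$ consist of $\Omega\times\RR\tr$, the common zeros of two distinct factors, and the points where a factor involving $p$ vanishes together with its $p$-gradient.

Near any remaining zero of $\Delta$, the complex zero set is a graph $p_1=\phi(x,p')$ in suitable coordinates $p=(p_1,p')$. Put $t:=p_1-\phi(x,p')$. By Puiseux's theorem with parameters, on each side of $t=0$ the function $G$ is a convergent series in a fractional power of $|t|$, with coefficients analytic in $(x,p')$. By \eqref{smooth}, $G$ is $C^\infty$ in $t$. Hence the two series are one and the same power series in $t$. \qed

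\medskip\noindent
{\bf Proof of Theorem~\ref{thm:contacts}.}
Fix a factor $h_i$, of degree $r_i$. If $\gamma_\zeta$ meets $\Omega$, let $T(\zeta)$ be the set of those angles of its certificate which are multiple zeros of $h_i\circ\gamma_\zeta$. Put
$$
\Theta(\zeta):=\prod_{\theta\in T(\zeta)}e^{-i\theta}.
$$

{\em Step 1.} Call $\zeta$ {\em good} if, on a dense open subset of some neighborhood of $\zeta$, the number $\#T$ is constant and $\Theta$ agrees with a function continuous on the whole neighborhood. We claim that all points outside a closed semialgebraic set $Z'$ of real codimension $\ge2$ are good.

We may assume that $h$ divides $g$. Suppose first that $g(\gamma_\zeta(0))\ne0$ and $\Psi(\zeta)\notin Z$. Let $\cO$ be the ring of analytic germs at $\Psi(\zeta)$. By \eqref{ham} the Taylor coefficients of $x(t)$ and $p(t)$ are analytic functions of $(x,p)$. Thus $v$, $y$ and all the moments $\sum_js_j^k\ell_j(x)$ are analytic.

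A Hankel determinant of these moments shows that the number of nodes $s_j$, which is at most $2r$, equals its local maximum off a proper analytic subset. There $Q(s):=\prod(s-s_j)$ is a monic orthogonal polynomial for these moments, so its coefficients lie in the field of fractions of $\cO$. The polynomial
$$
q(s):=h_i(s^2x-2sv+y)/h_i(x)
$$
is monic and lies in $\cO[s]$. As $\cO$ is a unique factorization domain, the monic greatest common divisor $Q_*$ of $Q$, $q$ and $q'$ lies in $\cO[s]$. Off a proper analytic subset its roots are exactly the $s_j$ with $\theta_j\in T$, and there $\Theta=Q_*(-i)/Q_*(i)$. By continuity the roots of $Q_*$ are always real, so this quotient is continuous. Hence $\zeta$ is good.

Since $\gamma_{e^{it}\zeta}(\theta)=\gamma_\zeta(\theta+t)$, the set of good points is invariant under rotations. Let $g_0$ be the top homogeneous part of $g$ and fix $2\deg g+1$ distinct angles $t_k$. If $g_0(\zeta)\ne0$, then $g\circ\gamma_\zeta$ is a nonzero trigonometric polynomial, so $g(\gamma_\zeta(t_k))\ne0$ for some $k$. We may therefore take for $Z'$ the closure of $\{g_0=0\}\cup\bigcup_ke^{-it_k}\Psi^{-1}(Z)$.

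\smallskip
{\em Step 2.} The complement of $Z'$ is connected, so the generic value of $\#T$ is a single number $n_i$. We now write $\Theta$ for the continuous function on $V_\CC\setminus Z'$ obtained in Step~1. It satisfies
\begin{equation}\label{equiv}
\Theta(e^{it}\zeta)=e^{in_it}\Theta(\zeta).
\end{equation}
Let $h_i(\zeta_0)\ne0$. The expression $e^{ir_i\theta}h_i(\gamma_\zeta(\theta))$ is a polynomial in $e^{i\theta}$ of degree $2r_i$. Its coefficients are continuous in $\zeta$, and the leading one is $2^{-r_i}h_i(\zeta)$. By continuity of roots, $\Theta$ has only finitely many cluster values at $\zeta_0$. The set of cluster values is also connected, since $Z'$ does not disconnect any ball. Thus $\Theta$ extends continuously to $\{h_i\ne0\}$.

Since $h_i$ is irreducible over $\CC$, the winding number of $h_i$ is an isomorphism of $H_1(\{h_i\ne0\};{\mathbb Z})$ onto ${\mathbb Z}$ (see \cite[Chapter 4, \S1]{Di}). The winding number of $\Theta$ is therefore an integer multiple of that of $h_i$. On the loop $e^{it}\zeta$, by \eqref{equiv}, this says that {\em $r_i$ divides $n_i$}.

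\smallskip
{\em Step 3.} Clearly $n_i\le r_i$, since $T$ consists of multiple zeros. To see that $n_i\ge1$, take $x_0\in\partial C$ with $h_i(x_0)=0$ and $dh(x_0)\ne0$. Let $f\in C^*$ be the supporting functional at $x_0$, normalized so that $\max_Kf=f(z)=1$, $z\in K$. The conic $x_0(1+\cos\theta)+z(1-\cos\theta)$ has the certificate formed by $f$ at $\theta=0$ and $\tr-f$ at $\theta=\pi$. It lies in $\Omega$ for all other $\theta$.

For nearby $\zeta$ all angles of the certificate are thus close to $0$ or $\pi$. They cannot all be close to $\pi$, for then $\tr\gamma_\zeta(\pi)=\sum\ell_j(\gamma_\zeta(\pi))$ would be close to $0$ instead of $2$. Near $x_0$ the polynomial $h_i$ does not change sign on $C$, so an angle close to $0$ belongs to $T(\zeta)$.

Hence $n_i=r_i$. For a dense set of $\zeta$, all $2r$ zeros of $h\circ\gamma_\zeta$ are now accounted for, which gives \eqref{factor}. The general case follows by passing to the limit. \qed

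\medskip
For $x,z\in C$ write $x\perp z$ if there is $f\in C^*$ with $\tr-f\in C^*$, $f(x)=0$ and $f(z)=\tr z$. This relation is symmetric and closed.

\begin{corollary}\label{cor:hyp}
$(a)$ $h(x+iu)\ne0$ for $x\in\Omega$, $u\in V$. Thus $h$ is a hyperbolic polynomial with hyperbolicity cone $\Omega$.

$(b)$ Every $v\in V$ has a decomposition $v=v_+-v_-$, $v_\pm\in C$, which minimizes $\tr v_-$, and then $v_+\perp v_-$.

$(c)$ If $x\perp z$ and $x+z\in\Omega$, then $h(ax+bz)=h(x+z)a^jb^{r-j}$ for some $j$ and all $a,b\in\RR$.
\end{corollary}

\Pf (a) Suppose $x\in\Omega$ and $h(x)=0$. By \eqref{factor}, $h$ vanishes identically on every extremal conic through $x$. Every $v\in V$ is the velocity of such a conic, so the lowest homogeneous part of $h(x+\cdot)$ vanishes identically, which is absurd. Now for $\zeta=x+iu$ we have $\gamma_\zeta(0)=m+x\in\Omega$, because $m\in C$. Hence $h(\zeta)\ne0$ by \eqref{factor}.

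(b) Write $\gamma_v=v_+(1+\cos\theta)+v_-(1-\cos\theta)$, use Lemma~\ref{lem:dual}(a), and take $f:=\frac12\sum(1+\cos\theta_j)\ell_j$.

(c) The conic $x(1+\cos\theta)+z(1-\cos\theta)$ is extremal and can meet $\partial C$ only at $\theta=0,\pi$. Apply \eqref{factor}. \qed

\section{From hyperbolic polynomials to Jordan algebras}\label{sec:jordan}

\subsection{Eigenvalues}

We may assume $h>0$ on $\Omega$. Let $\one\in\Omega$ maximize $h$ on $rK$, and normalize so that $h(\one)=1$. Then $dh(\one)=\tr$. Define $\lambda_1(v)\ge\dots\ge\lambda_r(v)$ by
$$
h(v-t\one)=\prod_{j=1}^r(\lambda_j(v)-t),
$$
and let $\rk v$ be the number of nonzero $\lambda_j(v)$. We use the following standard facts about hyperbolic polynomials \cite{Ga,ABG,HL}:

\smallskip
(H1) $C=\{\lambda_r\ge0\}$, and $\lambda_j(v+y)\ge\lambda_j(v)$ for $y\in C$.

(H2) The multiplicity of $h$ at $v\in V$ is $r-\rk v$. It equals the order of vanishing of $t\mapsto h(v+ty)$ at $0$ for any $y\in\Omega$.

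\smallskip\noindent
We have $\sum\lambda_j=\tr$. Also, $|v|^2:=\sum\lambda_j(v)^2$ is a quadratic form, and it is positive definite since $C$ contains no line. We use its inner product to identify $V^*$ with $V$. Then $\tr=\langle\one,\cdot\rangle$, and (H1) gives $|\lambda_j(v+u)-\lambda_j(v)|\le|u|$. If $\rk z=1$, then by (H2) $h$ is affine on all lines parallel to $z$. Corollary~\ref{cor:hyp}(c) and (H2) yield the key property
\begin{equation}\label{rank}
x\perp z,\quad x+z\in\Omega\quad\Longrightarrow\quad\rk x+\rk z=r.
\end{equation}

Call $x\in C$ {\em simple} if $\rk x=r-1$, and call $f:=\nabla\lambda_r(x)$ its {\em normal}. This is the only element of $C^*$ with $f(x)=0$ and $f(\one)=1$, and it satisfies $|f|\le1$. Let $\cA$ be the set of all normals.

\begin{lemma}\label{lem:compact}
The set $\cA$ is compact.
\end{lemma}

The proof, which rests on \eqref{rank}, is given in the appendix.

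\subsection{Self-duality}

\begin{lemma}\label{lem:self}
$C^*\subset C$.
\end{lemma}

\Pf Let $f$ be the normal at a simple point $x$ and put $M(f):=\max_Kf>0$. If $z\in K$ is a maximizer, then $x\perp z$ and $x+z\in\Omega$. By \eqref{rank}, $\rk z=1$, so $|z|=1$ and $M(f)\le1$. The maximizers form a convex subset of the unit sphere. Hence $z$ is unique and $M$ is differentiable at $f$ with gradient $z$.

By Lemma~\ref{lem:compact} we may choose $f$ to minimize $M$ on $\cA$. Write $\lambda_j:=\lambda_j(x)$. Let $a_j$ be the limit of $(\lambda_j(x+\eps z)-\lambda_j)/\eps$ along a suitable sequence $\eps\downarrow0$. Then $a_j\ge0$, $\sum a_j=1$, $a_r=f(z)$, and
$$
R(t):=-\frac{\partial_zh(x-t\one)}{h(x-t\one)}=\sum_{j=1}^r\frac{a_j}{t-\lambda_j}.
$$
Thus $u:=1/R$ is analytic at $0$, with
$$
u(0)=0,\qquad u'(0)=\frac1{a_r},\qquad u''(0)=\frac{2b}{a_r^2},\qquad b:=\sum_{j<r}\frac{a_j}{\lambda_j}.
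$$
Since $h$ is affine in the direction $z$, it vanishes at $x_t:=x-t\one+u(t)z$. For small $|t|$ this is a simple point, and its normal $f_t$ is a smooth function of $t$. From $f_t(x_t')=0$ we get $f_t(z)=1/u'(t)$. Therefore
$$
0=\frac d{dt}M(f_t)\Big|_{t=0}=\frac d{dt}f_t(z)\Big|_{t=0}=-2b.
$$
So $a_j=0$ for $j<r$ and $M(f)=a_r=1$.

It follows that $M=1$ on all of $\cA$. Now $f(z)=1$, $|f|\le1$ and $|z|=1$ force $f=z$. Hence $\cA\subset C$.

Finally, $\cA$ generates $C^*$. Indeed, if $v\notin C$, the segment $[\one,v]$ meets $\partial C$. As simple points are dense in $\partial C$, some $f\in\cA$ vanishes at the point of intersection, and then $f(v)<0$. \qed

\subsection{The Jordan product}

The spectral decomposition obtained below says that $h$ is isometric in the sense of \cite{BGLS}.

\medskip\noindent
{\bf Proof of $(i)\Rightarrow(ii)$ in Theorem~\ref{thm:main}.}
Since $h$ is square-free, the $v$ with distinct eigenvalues are dense. For such $v$ put $u_j(v):=\nabla\lambda_j(v)$, which lies in $C^*$ by (H1). Differentiating $\lambda_j(v+t\one)$, $\sum\lambda_j$ and $\sum\lambda_j^2$ shows that $u_j=u_j(v)$ satisfy
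\begin{equation}\label{frame}
u_j\in C^*,\qquad\tr u_j=1,\qquad\sum u_j=\one,\qquad\sum\lambda_j(v)u_j=v.
\end{equation}
If $(u_j')$ is any family satisfying \eqref{frame}, then
$$
\sum_{j,k}\langle u_j,u_k'\rangle(\lambda_j(v)-\lambda_k(v))^2=2\sum_j\lambda_j(v)^2-2|v|^2=0.
$$
All terms are nonnegative by Lemma~\ref{lem:self}, so $\langle u_j,u_k'\rangle=\delta_{jk}$. Thus the $u_j$ are orthonormal and are determined by \eqref{frame}.

Since $u_j\in C$ and $\tr u_j=|u_j|=1$, each $u_j$ has rank one. The homogeneous polynomial $h(\sum t_ju_j)$ is then affine in each $t_j$, so it equals $\prod t_j$. Consequently, for $t_1>\dots>t_r$ the point $y=\sum t_ju_j$ has eigenvalues $t_j$, and $u_j(y)=u_j$.

The function $\sum\lambda_j^3$ is a cubic form. Define a commutative product on $V$ by letting $\langle a\circ b,v\rangle$ be its polarization. For $y$ as above,
$$
y\circ y=\tfrac13\nabla\Big(\sum\lambda_j^3\Big)(y)=\sum t_j^2u_j,
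$$
and hence $u_j\circ u_k=\delta_{jk}u_j$. By density, $\one$ is a unit and $v^2\circ v^2=v\circ v^3$ for all $v$, where $v^2=v\circ v$ and $v^3=v\circ v^2$.

The multiplication operators $R_v$ are symmetric. Differentiating the last identity gives
$$
4R_{v^2}R_v=R_{v^3}+R_vR_{v^2}+2R_v^3.
$$
Subtracting the adjoint equation gives $5[R_{v^2},R_v]=0$, which is the Jordan identity. So $V$ is a Euclidean Jordan algebra. By \eqref{frame} and density, its cone of squares is $C$ and its trace is $\tr$. \qed

\section{Localized kernels on Jordan bodies}\label{sec:suff}

We now prove Theorem~\ref{thm:suff}. Affine maps change $\rho$ only up to equivalence. So let $K=\{x\in J_+:\tr x=1\}$, with Euclidean coordinates in which $\operatorname{diam}K\le4$. We use two results of Dai and Prymak \cite[Theorems 2.1, 2.2]{DP}, valid on every convex body. First,
\begin{equation}\label{DP1}
|Q(x)-Q(y)|\le cn\rho(x,y)\|Q\|_\infty,\quad Q\in\Pi_n.
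\end{equation}
Second, for each $x\in K$ there is $q\in\Pi_n$ with
\begin{equation}\label{DP2}
q(x)=1,\qquad0\le q(y)\le c\exp\big(-c'\sqrt{n\rho(x,y)}\big),\quad y\in K.
\end{equation}

\subsection{Weights of Jacobi type}\label{sec:jacobi}

Let $w_\alpha:=\prod\det_i^{\alpha_i}$, $d\mu:=w_\alpha dx$ and $r_i:=\deg\det_i$. Denote by $P_j$ the orthogonal projector onto $\cV_j(w_\alpha)$ and put $N:=\sum jP_j$.

The function $\rho(x,\cdot)^2$ is convex. Hence $y\mapsto\frac34x+\frac14y$ maps $B(x,2t)$ into $B(x,t)$. Since $\det_i(\frac34x+\frac14y)\ge4^{-r_i}\det_iy$, the measure $\mu$ is doubling.

Next, for $Q\in\Pi_n$ and $q$ from \eqref{DP2}, let $|Qq|$ attain its maximum at $z$. By \eqref{DP1}, $|Qq|\ge|Q(x)|/2$ on $B(z,c/n)$. Integrating over this ball, and using \eqref{DP2} and doubling, we get $|Q(x)|^2W(n;x)\le c\|Q\|_2^2$. That is,
\begin{equation}\label{chris}
S_n(x,x)\le c/W(n;x).
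\end{equation}

Identify $a\in J$ with the affine function $a(x)=\tr(a\circ x)$ on $K$. The form
$$
\Gamma_x(a,b):=(a\circ b)(x)-a(x)b(x)
$$
is nonnegative and depends only on the gradients of $a$ and $b$. It therefore defines $\Gamma(f,g)$ for all smooth $f,g$. This is the form dual to the Bures metric; see \cite{CJS}. Put $\cD f:=w_\alpha^{-1}\operatorname{div}(w_\alpha\Gamma\nabla f)$. On the ball and the simplex this is the classical operator.

The vector field $Z_a:=\Gamma(a,\cdot)$ equals $a\circ x-a(x)x$. Its flow $x\mapsto e^{tR_a}x/\tr(e^{tR_a}x)$ preserves $K$, so integration by parts along $Z_a$ produces no boundary terms. Thus
$$
-\int g\,\cD f\,d\mu=\int\Gamma(f,g)\,d\mu.
$$
The functions $\operatorname{div}Z_a+(d+1)a$ and $Z_a\log\det_i+r_ia$ are constant, the latter because $e^{tR_a}$ multiplies $\det_i$ by a constant. So $\cD a+(2\beta+1)a$ is constant, where $2\beta:=d+\sum\alpha_ir_i$. It follows that $\cD$ acts on $\Pi_j/\Pi_{j-1}$ as $-j(j+2\beta)$. By symmetry,
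$$
\beta^2-\cD=\Lambda^2,\qquad\Lambda:=N+\beta.
$$

We now follow the finite propagation speed method of \cite{CGT}. Let $\phi:=\sqrt{\ell_\xi+\eps}$. Since $\ell_\xi\circ\ell_\xi\le4\ell_\xi$, we have $\Gamma(\phi,\phi)\le1$. For a real polynomial $f$, $u:=\cos(t\Lambda)f$ and $s\in\RR$, the energy
$$
I(t):=\int e^{2s\phi}\big(u_t^2+\Gamma(u,u)+\beta^2u^2\big)d\mu
$$
satisfies $|I'|=4|s\int e^{2s\phi}u_t\Gamma(\phi,u)d\mu|\le2|s|I$. Hence
$$
\beta^2\|e^{s\phi}\cos(t\Lambda)f\|_2^2\le e^{2|st|}\int e^{2s\phi}\big(\Gamma(f,f)+\beta^2f^2\big)d\mu.
$$
This extends to $f\in C^1(\RR^d)$ by approximation. Letting $s\to\pm\infty$ and then $\eps\to0$, we see that the distribution kernel of $\cos(t\Lambda)$ is supported in $\{\rho\le|t|\}$.

Extend $\ha$ by a constant to the negative axis. Then $\ha(N/n)=\Phi(\Lambda/n)$, where $\Phi(s):=\ha(|s|-\beta/n)$ is even and bounded in the Schwartz class uniformly in $n$. Let $A:=n\rho(x,y)\ge1$. Write $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ is even,
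$$
\supp\hat\Phi_1\subset[-A/2,A/2],\qquad|\Phi_2(s)|\le c_kA^{-k}(1+|s|)^{-k}.
$$
The kernel of $\Phi_1(\Lambda/n)$ vanishes at $(x,y)$. That of $\Phi_2(\Lambda/n)$ is at most
$$
c_kA^{-k}\sum_{l\ge0}2^{-lk}\sqrt{S_{2^ln}(x,x)S_{2^ln}(y,y)}.
$$
With \eqref{chris} and doubling this proves \eqref{HL} for $w_\alpha$; for $A<1$, \eqref{chris} alone suffices. The constants depend on $\ha$ only through bounds for its support and its derivatives.

\subsection{Smooth perturbations}

All norms, adjoints and kernels below refer to $L^2(\mu)$. Let $\delta$ denote the commutator with multiplication by $n\rho(\cdot,z)$. An operator $T=T_n$ is called {\em local} if $\|\delta^kT\|\le c_k$ for all $k\ge0$, uniformly in $n$ and $z\in K$. By Schur's test, an operator whose kernel satisfies \eqref{HL} is local.

Put $T(t):=e^{itN}Te^{-itN}$. We call $T$ {\em regular} if $T(t)$ and each of its $t$-derivatives is local, uniformly in $t$. By Leibniz's rule, regularity is preserved by sums, products, adjoints and uniformly bounded inverses. A regular operator satisfies
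\begin{equation}\label{band}
\|P_lTP_j\|\le c_k(1+|l-j|)^{-k}.
\end{equation}

\begin{lemma}\label{lem:regular}
Let $X$ be multiplication by an affine function $a$ and let $\chi\in C_c^\infty(0,\infty)$ be real. Then $\chi(N/n)X\chi(N/n)$ is regular.
\end{lemma}

\Pf By the three-term relation, $X(t)=e^{it}A_++A_0+e^{-it}A_-$. Since $X$ and $\chi(N/n)$ are local, it suffices to show that $A_\pm\chi(N/n)$ is local. Put $Y_1:=[\Lambda^2,X]$ and $Y_2:=[\Lambda^2,Y_1]$. Then
$$
4A_\pm\Lambda(2\Lambda\pm1)=Y_2\pm Y_1(2\Lambda\mp1).
$$
So it is enough to prove that $n^{-k}Y_k$, $k=1,2$, applied in $x$ to a kernel $L_n(x,y)$ from \S\ref{sec:jacobi}, preserves the bound \eqref{HL}.

We have $Y_1=-2Z_a-\cD a$. The operator $Y_2$ equals $2[\cD,Z_a]$ up to a first order operator, and all coefficients are polynomials. Fix $x\in K^\circ$ and $b\in J$ with $b(x)=0$, $\Gamma_x(b,b)=1$. Let $U_b:=2R_b^2-R_{b\circ b}$ be the quadratic representation, which preserves $J_+$. The quadratic form of the second order coefficients of $[\cD,Z_a]$ at $x$ takes on $b$ the value
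$$
2\Gamma(b,Z_ab)-Z_a\Gamma(b,b)=(U_ba)(x)-a(x).
$$
Its modulus is at most $2\|a\|_\infty$, since $(U_b\one)(x)=1$. Diagonalize this form relative to $\Gamma_x$. Then the second order part of $Y_2$ at $x$ is a bounded combination of $d$ derivatives $\partial_v^2$, where $v=b\circ x$ with $b$ as above.

Each such $v$ is the velocity at $\theta=0$ of the ellipse $U_{\cos(\theta/2)\one+\sin(\theta/2)b}\,x$, which lies in $K$. Markov's inequality on $K$ and Bernstein's inequality on this ellipse give
$$
|\nabla Q(x)|+n|\partial_vQ(x)|+|\partial_v^2Q(x)|\le cn^2\|Q\|_\infty,\quad Q\in\Pi_n.
$$
Apply this to $q$ from \eqref{DP2} and to $qL_n(\cdot,y)$. By doubling, $\|qL_n(\cdot,y)\|_\infty$ is bounded by the right side of \eqref{HL} at $(x,y)$. Since $q(x)=1$, the quotient rule gives the required bounds. \qed

\medskip
The next lemma is an operator version of Szeg\H{o}'s factorization, obtained by the classical Toeplitz operator method (compare \cite{HeL}).

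\begin{lemma}\label{lem:factor}
Let $\tilde M$ be regular and self-adjoint, with $\tilde M\ge c>0$. Then there is a regular $F$ which does not raise degrees and satisfies $P_l\tilde MFP_j=\delta_{lj}P_j$ for $l\le j$. Its diagonal part $F_0:=\sum P_jFP_j$ is regular, and $F_0\ge c'>0$.
\end{lemma}

\Pf Let $\mathcal H$ be the space of square integrable $L^2(\mu)$-valued functions on the circle with only nonpositive frequencies. Let $\cT_s$ be the compression to $\mathcal H$ of multiplication by $\tilde M(\cdot+s)$. Then $\cT_s$ and $\cT_s^{-1}$ are positive and uniformly bounded. For $u\in L^2(\mu)$, viewed as a constant function, set $F(\cdot)u:=\cT_0^{-1}u$. Then $F(\cdot+s)u=\cT_s^{-1}u$.

Multiplication by $n\rho(\cdot,z)$ commutes with the projector onto $\mathcal H$. So Leibniz's rule bounds all $\delta^k\partial_s^l\cT_s^{-1}$. This bounds $\delta^k\partial_t^lF(t)u$ in $L^2(dt)$ for all $l$, and hence uniformly in $t$.

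The maps $u(t)\mapsto e^{isN}u(t-s)$ commute with $\cT_0$. Therefore $F(t)=e^{itN}Fe^{-itN}$ with $F:=F(0)$, and $F$ is regular. The block $P_lFP_j$ carries the frequency $l-j$. So $F$ does not raise degrees, and $\cT_0F(\cdot)u=u$ is the stated identity. Finally, $F_0$ is the mean of $F(t)$, and $\langle F_0u,u\rangle=\langle\cT_0^{-1}u,u\rangle\ge c'\|u\|^2$. \qed

\medskip\noindent
{\bf Proof of Theorem~\ref{thm:suff}.}
Doubling and \eqref{chris} hold for $w=\varphi w_\alpha$, and they give \eqref{HL} when $n\rho(x,y)\le1$. We may assume that $\ha$ vanishes near $0$. Indeed, this case applies to the terms of $\sum_{k\ge0}(L_{2^kn}-L_{2^{k+1}n})$. It shows that the series converges locally uniformly off the diagonal and obeys \eqref{HL} when $n\rho\ge1$. The sum there is $L_n$, because the operators on $L^2(w)$ with kernels $L_{2^kn}$ tend strongly to $\ha(0)I$.

So let $\supp\ha\subset[3\eta,1/\eta]$ and take $\chi=1$ on $[\eta,2/\eta]$ in Lemma~\ref{lem:regular}. Let $\tilde X_1,\dots,\tilde X_d$ be the operators obtained from the coordinate functions. Write $\varphi=c_0+\psi^2$ on $K$, where $c_0>0$ and $\psi=\sum_\nu\psi_\nu e^{i\nu\cdot x}$ is real, smooth and periodic. Put
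$$
B:=\sum_{\nu\in{\mathbb Z}^d}\psi_\nu e^{i\nu_1\tilde X_1}\cdots e^{i\nu_d\tilde X_d},\qquad\tilde M:=c_0+B^*B.
$$
By Duhamel's formula the regularity bounds of the exponentials grow polynomially in $\nu$. Hence $\tilde M$ is regular. If $M$ is multiplication by $\varphi$, then
\begin{equation}\label{close}
\|(M-\tilde M)P_j\|=O(n^{-\infty}),\quad2\eta n\le j\le n/\eta.
\end{equation}
To see this, discard the terms with $|\nu|>\sqrt n$ and truncate the exponential series at degree $\eta n/(4d)$. The errors are $O(n^{-\infty})$. On $\cV_j(w_\alpha)$, a product of at most $\eta n/2$ factors $\tilde X_i$ agrees with multiplication by the corresponding monomial.

Take $F$ from Lemma~\ref{lem:factor} and put $O_j:=FF_0^{-1/2}P_j$. The range of $O_j$ lies in $\Pi_j$, the range of $\tilde MO_j$ is orthogonal to $\Pi_{j-1}$, and $O_j^*\tilde MO_j=P_j$. For $3\eta n\le j\le n/\eta$, \eqref{band} and \eqref{close} show that the same relations hold for $M$ up to $O(n^{-\infty})$. After a correction of that size, $O_j$ therefore maps an orthonormal basis of $\cV_j(w_\alpha)$ to an orthonormal basis of $\cV_j(w)$ in $L^2(w)$.

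Consequently, the operator $T$ whose kernel is \eqref{Ln} for the weight $w$ satisfies
$$
T=\sum_j\ha(j/n)O_jO_j^*+O(n^{-\infty})=F\ha(N/n)F_0^{-1}F^*+O(n^{-\infty}).
$$
Thus $T$ is local.

Let $g_x$ be the kernel from \S\ref{sec:jacobi} at $x$, for a cutoff function equal to $1$ on $[0,1/\eta]$. Then $L_n(x,y)=\langle Tg_y,g_x\rangle$ and $\|(n\rho(\cdot,x))^kg_x\|_2\le c_kW(n;x)^{-1/2}$. Put $\phi:=n\rho(\cdot,x)$. In the double integral for $\langle Tg_y,g_x\rangle$, with variables $x',y'$, expand the $k$th power of
$$
\phi(y)=(\phi(y)-\phi(y'))+(\phi(y')-\phi(x'))+\phi(x').
$$
This gives
$$
(n\rho(x,y))^k|L_n(x,y)|\le c\sum_{k_1+k_2+k_3=k}\|(n\rho(\cdot,y))^{k_1}g_y\|_2\,\|\delta^{k_2}T\|\,\|\phi^{k_3}g_x\|_2,
$$
and \eqref{HL} follows. \qed

\section{Discussion}\label{sec:disc}

Theorem~\ref{thm:main} shows that no choice of weight can rescue the total degree kernels on a cylinder, a half-ball, a truncated cone, or the set $x_1^4+x_2^4\le1$. On a product of any two convex bodies $D_x$ is a product, so $H=H_1+H_2$ is not smooth. By Proposition~\ref{prop:smooth}, the passage to multivariate cutoff functions in \cite{IPX2} cannot be avoided by changing the weight.

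In dimensions $2$ and $3$ the list of domains in \cite{X2} already contains all semialgebraic convex examples. The first Jordan body which is not built from points and balls is the set of real symmetric $3\times3$ density matrices, in dimension $5$.

Semialgebraicity is used for the strict convexity of $G$, in Lemma~\ref{lem:analytic}, and to supply the polynomial $h$. We expect Theorem~\ref{thm:main} to hold for all convex bodies, but we have not proved this. We also do not know whether, on a Jordan body of dimension $d\ge2$, every weight with highly localized kernels has the form $\varphi\prod\det_i^{\alpha_i}$ with $\alpha_i>-1$.

\section{Appendix: Proof of Lemma~\ref{lem:compact}}\label{sec:app}

We begin with four observations.

\smallskip
(A) {\em If $h(v)\ne0$, then $\rk v_+$ is the number of positive eigenvalues of $v$.} Indeed, $v_++v_-\in\Omega$, since otherwise $h$ would vanish on the span of $v_+$ and $v_-$. By (H1), $\rk v_+$ and $\rk v_-$ are at least the numbers of positive and negative eigenvalues of $v$. By \eqref{rank} equality holds.

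\smallskip
(B) {\em If $x\in C$ and $\lambda_{j+1}(x)<t<\lambda_j(x)$, there is $x'\in C$ of rank $j$ with $|x-x'|\le2rt$.} Take $x':=v_+$ for $v:=x-t\one$. By minimality, $|v_-|\le\tr v_-\le rt$.

\smallskip
(C) {\em If $x\perp z$ and $z\ne0$, then $\rk(x+z)>\rk x$.} Otherwise $\rk(x+tz)\le\rk x$ for $0\le t\le1$. This is a polynomial condition, so it holds for all real $t$. By continuity of the eigenvalues $x-\eps z\in C$ for small $\eps>0$, which contradicts $x\perp z$.

\smallskip
For the last observation let $x\in C$ have rank $j$, $0<j<r$, and put $\nu:=r-j$. Define
$$
h_x(y):=\lim_{\eps\to0}\frac{h(x+\eps y)}{\eps^\nu\lambda_1(x)\cdots\lambda_j(x)}.
$$
This polynomial is homogeneous of degree $\nu$, with $h_x(\one)=1$. The roots of $t\mapsto h_x(y-t\one)$ are $\mu_i(y):=\lim_{\eps\downarrow0}\lambda_{j+i}(x+\eps y)/\eps$, $1\le i\le\nu$. They are monotone as in (H1), and $|\mu_i(y)|\le|y|$. Let $V_x$ be the space of all $u$ with $h_x(\cdot+u)=h_x$. By homogeneity of $h$, it contains $x$.

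\smallskip
(D) {\em Suppose $\mu_\nu(y)=0$ is a simple root. Then there is $z\in C$ with $z\perp x$, $z-y\in V_x$ and $|z|\le r|y|$. The point $x+z$ is simple, with normal $\nabla\mu_\nu(y)$.}

To prove this, first let $\mu_\nu(y)>0$. For small $\eps>0$ the point $v:=x-\eps y$ has $j$ positive and $\nu$ negative eigenvalues. Since $v+\eps|y|\one\in C$, minimality gives $|v_-|\le\eps r|y|$. Let $z$ be a limit point of $v_-/\eps$. Then $z\perp x$. By (A), $h$ has multiplicity $\nu$ at $v_+=x+\eps(v_-/\eps-y)$. In the limit, $h_x$ has multiplicity $\nu$ at $z-y$, which means that $z-y\in V_x$. If $\mu_\nu(y)=0$, apply this to $y+t\one$ and let $t\downarrow0$.

Now $f:=\nabla\mu_\nu(y)$ lies in $C^*$, satisfies $f(\one)=1$, and vanishes at $y$ and on $V_x$. So $f(x+z)=0$. As $\nu-1$ of the numbers $\mu_i(z)=\mu_i(y)$ are positive, $\rk(x+z)\ge r-1$. This proves (D).

\medskip
Let $f$ belong to the closure of the bounded set $\cA$. Consider sequences of simple points $x_n\to x_\infty\ne0$ whose normals tend to $f$. Choose one for which $\rk x_\infty$ is maximal. If $\rk x_\infty=r-1$, then $f\in\cA$. Suppose instead that $\eps_n:=\lambda_{r-1}(x_n)\to0$. We pass to subsequences freely.

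There is $1\le j\le r-2$ such that $\lambda_j(x_n)/\eps_n\to\infty$ while $\lambda_{j+1}(x_n)/\eps_n$ is bounded. By (B),
$$
x_n=x_n'+\eps_ny_n,\qquad x_n'\in C,\quad\rk x_n'=j,\quad y_n\to y,
$$
and $t_n:=\lambda_j(x_n')$ satisfies $\eps_n/t_n\to0$. Put $\nu:=r-j\ge2$ and $\pi_n:=\prod_{i\le j}\lambda_i(x_n')$. Since the eigenvalues are $1$-Lipschitz,
$$
|h(x_n'+t_nu)|\le2^j\pi_nt_n^\nu\quad\mbox{for }|u|\le1.
$$
So the polynomials $h(x_n'+t_n\,\cdot)/(\pi_nt_n^\nu)$ have bounded coefficients. Their lowest homogeneous parts are $h_{x_n'}$. Hence $h_{x_n'}$ converges to a polynomial $g$, and
$$
\frac{h(x_n'+\eps_n\,\cdot)}{\pi_n\eps_n^\nu}=h_{x_n'}+O(\eps_n/t_n)\to g.
$$
It follows that $t\mapsto g(y-t\one)$ has the simple root $0$ and $\nu-1$ roots $\ge1$. It also follows that $f=\nabla g(y)/\partial_\one g(y)$.

Subtract from $y$ a multiple of $\one$, tending to $0$, so that the least root for $h_{x_n'}$ becomes $0$. Then (D) gives a bounded sequence $z_n\perp x_n'$ such that the points $x_n'+z_n$ are simple and their normals tend to $f$. Moreover $|z_n|\ge\mu_1(z_n)\ge1/2$ for large $n$. Hence $z_n\to z\ne0$ and $z\perp x_\infty$. By (C), the limit $x_\infty+z$ of $x_n'+z_n$ has larger rank than $x_\infty$. This contradicts the choice of the sequence. \qed

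\end{document}
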